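\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\Fb}{\breve{F}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
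\newcommand{\st}{\mathrm{st}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Bdr}{\mathbf{B}^+_{\dR}}
\newcommand{\Bst}{\mathbf{B}^+_{\st}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}

\title{Generic finiteness and universality for the cohomology of
$\Qp$-local systems on rigid analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
The geometric cohomology of a $\Qp$-local system without a lattice on a smooth proper rigid
analytic space is a Banach--Colmez space, and it may be infinite-dimensional. We show that
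finite-dimensionality is nevertheless a Zariski open condition on the representations of the
topological fundamental group, for every smooth proper space over a finite extension of
$\Qp$. On a curve, it thus holds for almost all representations. Whenever it holds, so does
the potentially semistable comparison theorem. For unrestricted local systems, we show that
every Banach--Colmez space, and every almost $\mathbb{C}_p$-representation, is the first
cohomology of a local system on one fixed projective threefold.
\end{abstract}

Let $p$ be a prime, let $K$ be a finite extension of $\Qp$ with absolute Galois group $G_K$,
and let $C$ be the completion of an algebraic closure of $K$. Cohomology of local systems
will always be pro-\'etale cohomology. Given a rigid space $X$ over $K$ and a principal
covering of its Berkovich space with discrete group $\Gamma$, each finite-dimensional
$\Qp$-linear representation of $\Gamma$ defines a $\Qp$-local system on $X$. We call such
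local systems \emph{topological}. Our main result is the following.

\begin{theorem} \label{T:main}
Let $X$ be a smooth proper rigid analytic space over $K$, with a principal
$\Gamma$-covering of its Berkovich space. Let $S$ be a rigid analytic space over $\Qp$ and
let $\rho: \Gamma \to \GL_n(\calO(S))$ be a homomorphism. For a classical point $s \in S$,
let $\VV_s$ be the topological local system defined by $\rho_s$. Let $Z$ be the set of $s$
for which some $H^i(X_C, \VV_s)$ is infinite-dimensional over $\Qp$.
\begin{enumerate}
\item[(a)]
The set $Z$ is Zariski closed in $S$. It is nowhere dense in each irreducible component of
$S$ on which at least one $\rho_s$ has bounded image.
\item[(b)]
For $s \notin Z$, the groups $H^i(X_C, \VV_s)$ are zero for $i > 2\dim(X)$, and do not
change if $C$ is replaced by a larger complete algebraically closed field. They have the same
dimensions as the de Rham cohomology groups of $\rho_s$, and they are semistable
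representations of $G_L$ for a finite extension $L/K$ which does not depend on $n$, $\rho$
or $s$.
\end{enumerate}
\end{theorem}

For instance, if $X$ is a connected curve, then the fundamental group of its Berkovich space
is free, say of rank $g$. The theorem then gives finite-dimensionality for all
$\rho \in \GL_n(\Qp)^g$ outside a closed set of measure zero (Corollary~\ref{C:curves}).
The set $Z$ is in general analytic but not algebraic (Example~\ref{exa:Tate}).

For local systems which admit a $\Zp$-lattice, finite-dimensionality follows from a theorem
of Scholze \cite[Theorem~5.1]{scholze}. Kedlaya and Liu \cite{kl} set out to remove the
lattice hypothesis, their first example being a topological local system on a Tate curve.
Their assertion over algebraically closed fields, \cite[Theorem~0.1(a)]{kl}, is now known to
fail, already for a topological local system of rank one on $\Gm^{\an}/p^{\ZZ}$; see
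\cite[\S 1.1]{lnrz} for this example and its provenance. What holds in general, by
Ansch\"utz--Le Bras--Mann \cite{albm} and Li--Nizio\l--Reinecke--Zavyalov \cite{lnrz}, is
that the cohomology groups are \emph{Banach--Colmez spaces}, that is, they are built from
finitely many copies of $\Qp$ and of $C$. This leaves two questions: when are the copies of
$C$ absent, and which Banach--Colmez spaces occur? Theorem~\ref{T:main} addresses the first
question, by showing that the conclusion sought in \cite{kl} propagates from the bounded
representations to a Zariski open set. The second question has the following answer.

\begin{theorem} \label{T:universal}
There is a smooth projective threefold $X_0$ over $\Qp$ with the following properties.
\begin{enumerate}
\item[(a)]
For every complete algebraically closed extension $C'$ of $\Qp$, every Banach--Colmez space
over $C'$ is isomorphic to $H^1(X_{0,C'}, \VV)$ for some $\Qp$-local system $\VV$ on
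$X_{0,C'}$.
\item[(b)]
Every almost $\mathbb{C}_p$-representation of $G_K$ in the sense of Fontaine \cite{fontaine}
is isomorphic to $H^1(X_{0,C}, \VV)$ for some $\Qp$-local system $\VV$ on $X_{0,K}$.
\end{enumerate}
\end{theorem}

In particular, the class of Banach--Colmez spaces in the theorems of \cite{albm, lnrz}
cannot be replaced by any smaller class.

The proof of Theorem~\ref{T:main} has two steps. We first glue the comparison theorem of
Colmez and Nizio\l\ \cite{cn1, cn2} for overconvergent affinoids along the given covering.
This attaches filtered $(\varphi, N)$-modules to a representation of $\Gamma$, and shows that
the cohomology is finite-dimensional exactly when a Hodge--de Rham spectral sequence
degenerates and these modules are weakly admissible (Theorem~\ref{T:criterion}). Since the
representation enters only through the gluing, the Frobenius eigenvalues lie in a fixed
finite set, and the criterion is constructible on $S$. The second step is to pass across the
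loci where the Betti and Hodge numbers jump. For this we return to pro-\'etale cohomology,
where finite-dimensionality visibly persists on infinitesimal thickenings of a point, and
apply the criterion to these thickenings (Lemma~\ref{L:specialization}).
Theorem~\ref{T:universal} is proved independently in \S\ref{S:universal}, by using Poincar\'e
duality to turn a presentation of a Banach--Colmez space into an iterated extension of local
systems.

Several ingredients have a history. The de Rham cohomology of topological local systems was
studied for $p$-adically uniformized varieties by Schneider \cite{schneider} and
Iovita--Spiess \cite{iovita-spiess}. The idea of deducing weak admissibility from
finite-dimensionality is that of Colmez--Nizio\l\ \cite{cn0}, and rests on
Colmez--Fontaine \cite{colmez-fontaine}. The openness of weak admissibility in flat families
is familiar from Rapoport--Zink \cite{rapoport-zink} and Hellmann \cite{hellmann}, and
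Lemma~\ref{L:constructible} is a variant of their arguments.

These results fall short of a full description of the local systems with finite-dimensional
cohomology. We prove no finiteness statement for local systems which are not topological. We
also do not know whether Theorem~\ref{T:main}(a) extends to spaces over $C$ which have no
model over a finite extension of $\Qp$.

\section{Topological local systems}
\label{S:topological}

We first express the cohomology of a topological local system through cohomology with
constant coefficients on finitely many pieces.

\begin{hypothesis} \label{H:main}
Until the end of \S\ref{S:applications}, fix a smooth proper rigid space $X$ over $K$ of
dimension $d$, a discrete group $\Gamma$, and a principal $\Gamma$-covering of the Berkovich
space $|X|$. For a finite-dimensional $\Qp$-linear representation $V$ of $\Gamma$, let $\VV$
be the associated local system. Let $\calV$ be the associated vector bundle with integrable
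connection, and put $H^i_{\dR}(X,V) = H^i(X, \calV \otimes \Omega^\bullet_X)$. The
\emph{Hodge filtration} is induced by the subcomplexes $\calV \otimes \Omega_X^{\geq j}$.
\end{hypothesis}

\begin{defn} \label{D:covering}
Since $X$ is proper, it underlies a unique proper dagger space \cite[Theorem~2.27]{gk1}. Fix
a covering of this dagger space by dagger affinoids $U_1, \dots, U_m$ such that the
$\Gamma$-covering is trivial over each compact set $|U_a|$. (Start from any finite dagger
affinoid covering and refine it by rational subdomains.) For a nonempty subset
$I \subseteq \{1, \dots, m\}$, let $\Sigma_I$ be the set of connected components of
$\bigcap_{a \in I} U_a$. We write $U_\sigma$ for the dagger affinoid corresponding to
$\sigma \in \Sigma_I$. The finite set $\Sigma = \coprod_I \Sigma_I$ is partially ordered: for
$\sigma \in \Sigma_I$ and $\sigma' \in \Sigma_{I'}$, we put $\sigma \leq \sigma'$ if
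$I \subseteq I'$ and $U_{\sigma'} \subseteq U_\sigma$.

A \emph{diagram} is a functor $\sigma \mapsto V_\sigma$ from $\Sigma$ to $\Qp$-vector spaces.
Every diagram is the filtered union of its finite-dimensional subdiagrams. A
$\Qp[\Gamma]$-module $V$ of any dimension defines a diagram, in which $V_\sigma \cong V$ is the
space of sections over $|U_\sigma|$ of the associated locally constant sheaf.
\end{defn}

\begin{defn} \label{D:twist}
Let $M$ be a contravariant functor from the dagger affinoid opens of $X$ to the derived
$\infty$-category of $\Qp$-vector spaces, possibly with additional structure. For a diagram
$V$, form the \v{C}ech complex
\[
M(V) = \holim_{I \neq \emptyset}\ \bigoplus_{\sigma \in \Sigma_I}
M(U_\sigma) \otimes_{\Qp} V_\sigma.
\]
This is a finite limit. Hence it is exact in $V$, commutes with filtered colimits in $V$, and
has a spectral sequence
\begin{equation} \label{eq:cech}
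E_1^{a,b} = \bigoplus_{|I| = a+1}\ \bigoplus_{\sigma \in \Sigma_I}
H^b(M(U_\sigma)) \otimes_{\Qp} V_\sigma \Longrightarrow H^{a+b}(M(V))
\qquad (0 \leq a < m).
\end{equation}
When $M(U)$ is the overconvergent de Rham complex $\Omega^\bullet(U)$, we write $\dR(V)$ for
$M(V)$.
\end{defn}

\begin{remark} \label{R:cech}
The coherent cohomology and the pro-\'etale cohomology of $U_\sigma$ are the colimits of the
corresponding cohomologies of the neighborhoods of $|U_\sigma|$ in $|X|$. Trivializations of
the covering extend to such neighborhoods. By compactness, intersections of neighborhoods of
the $|U_a|$ are cofinal among neighborhoods of their intersection. For these two theories and
a finite-dimensional representation $V$, the complex $M(V)$ is therefore a filtered colimit
of \v{C}ech complexes of ordinary coverings of $X$. It follows that
$M(V) = R\Gamma(X_C, \VV(r))$ if $M(U) = R\Gamma(U_C, \Qp(r))$, and that
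$M(V) = R\Gamma(X, \calV \otimes \Omega^j_X)$ if $M(U) = \Omega^j(U)$. In particular, $\dR(V)$
computes $H^i_{\dR}(X,V)$ with its Hodge filtration.
\end{remark}

\section{Hyodo--Kato cohomology with coefficients}

We next attach $(\varphi,N)$-modules to a diagram. Let $\Fb$ be the completion of the maximal
unramified extension of $\Qp$, and let $\Bst \subset \Bdr$ and $t \in \Bdr$ be as usual (with
$\log p = 0$). The following is the local input. All topologies are forgotten after forming the
completed tensor products.

\begin{theorem}[Colmez--Nizio\l] \label{T:CN}
To a smooth dagger affinoid $U$ over $K$, one can attach a complex $R\Gamma_{\HK}(U_C)$ of
$\Fb$-vector spaces, with a semilinear Frobenius $\varphi$, an operator $N$ satisfying
$N\varphi = p\varphi N$, and a semilinear action of $G_K$ commuting with both. Its cohomology
is finite-dimensional, and $\varphi$ acts bijectively on it. In addition, there are the
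following $G_K$-equivariant maps.
\begin{enumerate}
\item[(a)]
A quasi-isomorphism
$\iota: R\Gamma_{\HK}(U_C) \otimes_{\Fb} \Bdr \to \Omega^\bullet(U) \otimes_K \Bdr$ of
complexes of $\Bdr$-modules.
\item[(b)]
For $r \geq \dim(U)$, a map
\[
\fib\Big( [R\Gamma_{\HK}(U_C) \otimes_{\Fb} \Bst]^{N=0,\, \varphi = p^r}
\xrightarrow{\ \iota\ } \Omega^\bullet(U) \mathbin{\widehat{\otimes}}_K \Bdr/t^{r-\bullet} \Big)
\longrightarrow R\Gamma(U_C, \Qp(r))
\]
which is an isomorphism on cohomology in degrees $\leq r$. The brackets denote derived
eigenspaces.
\end{enumerate}
All of these data are functorial in $U$ at the level of derived $\infty$-categories.
\end{theorem}
\begin{proof}
This is the basic comparison theorem of \cite{cn2}, which builds on \cite{cn1}, for varieties
defined over $K$. We have extended scalars to $\Fb$. The de Rham cohomology of $U$ is
finite-dimensional by \cite{gk2}, and this allows us to omit the completions on the other
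tensor products.
\end{proof}

Applying Definition~\ref{D:twist} to $R\Gamma_{\HK}(U_C)$, we obtain for each diagram $V$ a
complex $\HK(V)$ and $G_K$-equivariant isomorphisms
\begin{equation} \label{eq:iota}
\iota: H^i(\HK(V)) \otimes_{\Fb} \Bdr \cong H^i(\dR(V)) \otimes_K \Bdr.
\end{equation}
We need to descend these to a single finite extension of $K$. For a finite extension $L/K$,
let $I_L \subset G_L$ be the inertia group and put $L_0 = L \cap \Fb$.

\begin{lemma} \label{L:Sen}
Let $H$ be a finite-dimensional $\Fb$-vector space with a bijective Frobenius and a commuting
semilinear action of $G_K$. Suppose that $H \otimes_{\Fb} C$ has a basis fixed by $G_K$. Then
$I_K$ acts on $H$ through a finite quotient. If $I_L$ acts trivially, then
$H = H^{G_L} \otimes_{L_0} \Fb$.
\end{lemma}
\begin{proof}
The hypothesis implies that the action is continuous. Let $H = \bigoplus H_\lambda$ be the
slope decomposition, choose $h \geq 1$ such that all $h\lambda$ are integers, and put
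$T = \bigoplus H_\lambda^{\varphi^h = p^{h\lambda}}$. By the Dieudonn\'e--Manin theorem, $T$ is
a $\QQ_{p^h}$-form of $H$, and it is stable under $\varphi$ and $I_K$. The
$\Fb[I_K]$-module $T \otimes_{\Qp} \Fb$ is a sum of $h$ terms, one for each embedding of
$\QQ_{p^h}$ into $\Fb$. One of them is $H$, and $\varphi \otimes 1$ permutes them transitively.
Hence $T \otimes_{\Qp} C \cong (H \otimes_{\Fb} C)^{\oplus h}$ has a basis fixed by $I_K$. By
Sen's theorem \cite{sen}, a $\Qp$-representation of $I_K$ with this property has finite image.
The last assertion is Hilbert's Theorem 90 for the continuous action of $G_L/I_L$ on $\Fb$.
\end{proof}

\begin{prop} \label{P:descent}
There exist a finite extension $L/K$ and a polynomial $P \in \Qp[T]$ with $P(0) \neq 0$ such
that for every diagram $V$ and every $i$, the $L_0$-vector space $D^i(V) = H^i(\HK(V))^{G_L}$
has the following properties.
\begin{enumerate}
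\item[(a)] We have $D^i(V) \otimes_{L_0} \Fb = H^i(\HK(V))$.
\item[(b)] The map \eqref{eq:iota} is the $\Bdr$-linear extension of an isomorphism
$D^i(V) \otimes_{L_0} L \cong H^i(\dR(V)) \otimes_K L$, which is natural in $V$.
\item[(c)] For $f = [L_0 : \Qp]$, the operator $P(\varphi^f)$ is zero on $D^i(V)$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{L:Sen} and Theorem~\ref{T:CN}(a), we can choose $L$ such that $I_L$ acts
trivially on the finitely many nonzero groups $H^b_{\HK}(U_{\sigma,C})$. Choose
$P_0 \in \Qp[T]$ with $P_0(0) \neq 0$ such that $P_0(\varphi^f)$ kills their $G_L$-invariants,
and put $P = P_0^m$.

Suppose that $V$ is finite-dimensional. The action of $I_L$ on $H^i(\HK(V))$ is unipotent by
\eqref{eq:cech}, and has finite image by \eqref{eq:iota} and Lemma~\ref{L:Sen}. It is
therefore trivial, and (a) follows from Lemma~\ref{L:Sen}. Taking $G_L$-invariants in
\eqref{eq:iota} gives (b). On semilinear representations spanned by their invariants, the
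functor of invariants is exact. So \eqref{eq:cech} descends to a spectral sequence with $m$
columns converging to $D^i(V)$, and this gives (c). The general case follows by passing to
filtered colimits.
\end{proof}

\begin{defn} \label{D:slopes}
Fix $L$ and $P$ as above. For an $L_0$-module $M$, write $M_L = M \otimes_{L_0} L$. Factor
$P = \prod_\lambda P_\lambda$ in $\Qp[T]$, where the roots of $P_\lambda$ have valuation
$f\lambda$. Every $\varphi$-stable $L_0$-subspace $M \subseteq D^i(V)$ is then the direct sum of
the subspaces $M_\lambda = \ker(P_\lambda(\varphi^f) \mid M)$. If $M$ is finite-dimensional,
this is its slope decomposition.

If $V$ is a finite-dimensional representation of $\Gamma$, then the Hodge filtration and
Proposition~\ref{P:descent}(b) make $D^i(V)$ a filtered $(\varphi,N)$-module over $L$, with
$\Fil^0 = D^i(V)_L$ and $\Fil^{d+1} = 0$.
\end{defn}

\section{A criterion for finiteness}

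Recall that a filtered $(\varphi,N)$-module $D$ is \emph{weakly admissible} if
$t_H(D) = t_N(D)$, and $t_H(M) \leq t_N(M)$ for every subspace $M$ stable under $\varphi$ and
$N$. We use the theorem of Colmez and Fontaine in the following form.

\begin{theorem}[Colmez--Fontaine, Fargues--Fontaine] \label{T:CF}
Let $D$ be a filtered $(\varphi,N)$-module over $L$ with $\Fil^0 D_L = D_L$, and let $r$ be
sufficiently large. Then the complex $[D \otimes_{L_0} \Bst]^{N=0,\,\varphi=p^r}$ has
cohomology only in degree $0$. The kernel and cokernel of
\[
\beta_D: (D \otimes_{L_0} \Bst)^{N=0,\,\varphi=p^r} \to (D_L \otimes_L \Bdr)/\Fil^r
\]
are both finite-dimensional over $\Qp$ if and only if $D$ is weakly admissible. In that case,
$\beta_D$ is surjective, and $\ker(\beta_D)(-r)$ is a semistable representation of $G_L$ of
dimension $\dim_{L_0} D$ whose filtered $(\varphi,N)$-module is $D$.
\end{theorem}
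\begin{proof}
See \cite{colmez-fontaine}, \cite[Chapter~10]{fargues-fontaine} and \cite[\S 5]{cn0}. In the
language of \cite{fargues-fontaine}, the kernel and cokernel are, up to a Tate twist, $H^0$ and
$H^1$ of the vector bundle attached to $D$ on the Fargues--Fontaine curve. Both are
finite-dimensional exactly when this bundle is semistable of slope $0$, and this is equivalent
to weak admissibility.
\end{proof}

\begin{theorem} \label{T:criterion}
For a finite-dimensional $\Qp$-linear representation $V$ of $\Gamma$, the following conditions
are equivalent.
\begin{enumerate}
\item[(a)] Every $H^i(X_C, \VV)$ is finite-dimensional over $\Qp$.
\item[(b)] The spectral sequence
$E_1^{j,k} = H^k(X, \calV \otimes \Omega^j_X) \Rightarrow H^{j+k}_{\dR}(X,V)$ degenerates at
$E_1$, and every $D^i(V)$ is weakly admissible.
\end{enumerate}
When they hold, $H^i(X_C,\VV)$ is a semistable representation of $G_L$ with filtered
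$(\varphi,N)$-module $D^i(V)$.
\end{theorem}
\begin{proof}
Take any $r \geq 2d+2$ which is large enough for Theorem~\ref{T:CF} to apply to all of the
$D^i = D^i(V)$. Put
\[
A = [\HK(V) \otimes_{\Fb} \Bst]^{N=0,\,\varphi=p^r}, \qquad
Q = (\dR(V) \otimes_K \Bdr)/\Fil^r.
\]
The complex $Q$ does not change if we use completed tensor products on the $U_\sigma$. Indeed,
on graded pieces this is the compatibility of $H^k(X, \calV \otimes \Omega^j_X)$ with base
change from $K$ to $C$; these groups are finite-dimensional by \cite{kiehl}.

The fiber of the map in Theorem~\ref{T:CN}(b) has no cohomology in degrees $\leq r$, and
Definition~\ref{D:twist} preserves this property. By Remark~\ref{R:cech}, we obtain
\begin{equation} \label{eq:syntomic}
H^i(X_C, \VV(r)) \cong H^i(\fib(A \to Q)) \qquad (i < r).
\end{equation}
By the first assertion of Theorem~\ref{T:CF}, $H^i(A)$ is the source of $\beta_{D^i}$.

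The complex $\dR(V)$ has a finite filtration whose graded pieces have finite-dimensional
cohomology. Like any such complex over a field, it decomposes in the filtered derived category
as the direct sum of the filtered spaces $H^i_{\dR}(X,V)[-i]$ and of finitely many acyclic
complexes $Ke \to Ke'$, where $e$ and $e'$ have filtration degrees $a < b$. Here
$0 \leq a < b \leq d$. The acyclic summands account for the nonzero differentials of the
spectral sequence, so they are absent exactly when it degenerates at $E_1$. Each of them
contributes to $Q$ a complex $\Bdr/t^{r-a} \to \Bdr/t^{r-b}$, whose cohomology
$t^{r-b}\Bdr/t^{r-a}\Bdr$ is infinite-dimensional over $\Qp$. Thus
\[
H^i(Q) = (D^i_L \otimes_L \Bdr)/\Fil^r \ \oplus\ T^i,
\]
where each $T^i$ is zero or infinite-dimensional, and all $T^i$ vanish if and only if the
spectral sequence degenerates.

The map $A \to Q$ factors through $\dR(V) \otimes_K \Bdr$, to whose cohomology the acyclic
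summands do not contribute. By Proposition~\ref{P:descent}(b), it therefore induces
$(\beta_{D^i}, 0)$ on $H^i$. Now \eqref{eq:syntomic} gives $G_L$-equivariant exact sequences
\[
0 \to \coker(\beta_{D^{i-1}}) \oplus T^{i-1} \to H^i(X_C,\VV(r)) \to \ker(\beta_{D^i}) \to 0
\qquad (i < r).
\]
The terms $D^i$ and $T^i$ vanish for $i > 2d$, and $r$ may be taken arbitrarily large. All of
the assertions thus follow from Theorem~\ref{T:CF}.
\end{proof}

\section{Variation in families}
\label{S:families}

We now study the criterion of Theorem~\ref{T:criterion} as the representation varies.

\begin{hypothesis}
In \S\ref{S:families}, let $B$ be an affinoid algebra over $\Qp$, and let $\bV$ be a finite
free $B$-module with a $B$-linear action of $\Gamma$. For any $B$-algebra $\Lambda$, abbreviate
$\dR(\bV \otimes_B \Lambda)$ and $D^i(\bV \otimes_B \Lambda)$ to $\dR(\Lambda)$ and
$D^i(\Lambda)$. The operators $\varphi$ and $N$ and the action of $L_0$ on $D^i(\Lambda)$ are
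$\Lambda$-linear.
\end{hypothesis}

\begin{lemma} \label{L:perfect}
The complex $\dR(B)$ of $K \otimes_{\Qp} B$-modules has a filtration in the derived sense,
with $\Fil^0 = \dR(B)$ and $\Fil^{d+1} = 0$, whose terms are perfect over $B$. For every
$B$-algebra $\Lambda$ of finite dimension over $\Qp$, the induced filtration on
$\dR(\Lambda) = \dR(B) \otimes^{\mathbf{L}}_B \Lambda$ is the Hodge filtration.
\end{lemma}
\begin{proof}
The representation $\bV$ defines a vector bundle $\calE$ on $X \times_{\Qp} \Spa(B)$ with a
connection along $X$. Put $F^j = R\Gamma(X \times_{\Qp} \Spa(B), \calE \otimes \Omega^{\geq j}_X)$.
Using the completions of the $U_\sigma$, we can represent $F^j$ by a bounded \v{C}ech complex of
flat $B$-modules. Its cohomology is finite over $B$ by \cite{kiehl}. Hence $F^j$ is perfect,
and for $\Lambda$ as in the statement, $F^j \otimes^{\mathbf{L}}_B \Lambda$ is the $j$-th term of
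the Hodge filtration for $\bV \otimes_B \Lambda$.

Restriction to the completions gives a map $\dR(B) \to F^0$. The source is perfect, because
the $U_\sigma$ have finite-dimensional de Rham cohomology. By Remark~\ref{R:cech}, the map
becomes a quasi-isomorphism after derived reduction modulo any maximal ideal of $B$. It is
therefore a quasi-isomorphism.
\end{proof}

For every $B$-algebra $\Lambda$, we filter $\dR(\Lambda)$ by base change. We then filter
$D^i(\Lambda)_L = H^i(\dR(\Lambda)) \otimes_K L$ by the images of the
$H^i(\Fil^j \dR(\Lambda)) \otimes_K L$. If $\Lambda$ is noetherian, all of these are finite
$\Lambda$-modules. Since the slope decomposition of Definition~\ref{D:slopes} needs no topology
on $\Lambda$, the criterion now makes sense at every point of $\Spec B$.

\begin{defn} \label{D:good}
Let $\Lambda$ be an artinian local $B$-algebra, for example a field. A \emph{subobject} of
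$D^i(\Lambda)$ is a $\Lambda$-submodule $M$ stable under $L_0$, $\varphi$ and $N$. Its
\emph{degree} is
\[
\deg(M) = \sum_{j \geq 1} \len_\Lambda(M_L \cap \Fil^j) -
\sum_\lambda \lambda \cdot \len_\Lambda((M_\lambda)_L).
\]
We say that $\Lambda$ is \emph{good} if the following conditions hold, and \emph{bad}
otherwise.
\begin{enumerate}
\item[(i)] We have
$\sum_{i,j} \len_\Lambda H^i(\gr^j \dR(\Lambda)) = \sum_i \len_\Lambda H^i(\dR(\Lambda))$.
\item[(ii)] Each $D^i(\Lambda)$ has degree $0$.
\item[(iii)] No $D^i(\Lambda)$ has a subobject of positive degree.
\end{enumerate}
A point of $\Spec B$ is good or bad according as its residue field is.
\end{defn}

\begin{lemma} \label{L:good finite}
If $\Lambda$ is local and finite-dimensional over $\Qp$, then $\Lambda$ is good if and only if
the local system attached to $\bV \otimes_B \Lambda$ has finite-dimensional cohomology on $X_C$.
\end{lemma}
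\begin{proof}
Condition (i) is the degeneration in Theorem~\ref{T:criterion}(b), and $\deg$ is a fixed
positive multiple of $t_H - t_N$. It remains to see that, given (ii), weak admissibility can be
tested on $\Lambda$-submodules. If it fails, the first step of the Harder--Narasimhan
filtration has positive degree. This step is preserved by all automorphisms, hence by
$\Lambda^\times$, and hence by $\Lambda$.
\end{proof}

\begin{lemma} \label{L:constructible}
Every irreducible closed subset of $\Spec B$ has a nonempty open subset whose points are
either all good or all bad.
\end{lemma}
\begin{proof}
Let $\mathfrak{p}$ be the generic point. By generic freeness, we can invert one nonzero element
of $B/\mathfrak{p}$ to get a ring $R$ over which the following modules are free: $D^i(R)$, the
cohomology modules of $\Fil^j \dR(R)$ and $\gr^j \dR(R)$, and the cokernels of
$H^i(\Fil^j \dR(R)) \to H^i(\dR(R))$. All of these then commute with any base change on $R$.
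(For $D^i$, this can be checked after extending scalars from $L_0$ to $L$.) Moreover,
$D^i(R)_L$ is filtered by direct summands, compatibly with base change. Each of the conditions
(i) and (ii) thus holds either everywhere or nowhere on $\Spec R$.

Fix $i$, and let $G$ be the scheme over $R$ parametrizing locally direct summands $M$ of
$D^i(R)$ which are stable under $L_0$, $\varphi$ and $N$. It is closed in a finite union of
Grassmannians, so it is projective. On $G$, the ranks of the $M_\lambda$ are locally constant,
and the fiber dimensions of $M_L \cap \Fil^j$ are upper semicontinuous. The locus where
$\deg(M) > 0$ is therefore closed, and so is its image $Z_i \subseteq \Spec R$.

We claim that a point with residue field $\kappa$ lies in $Z_i$ if and only if $D^i(\kappa)$
has a subobject of positive degree. Only one direction needs proof. If the point lies in $Z_i$,
then $D^i(\kappa')$ has such a subobject for some finite extension $\kappa'/\kappa$. Over
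$\kappa$, the object $D^i(\kappa')$ is a finite direct sum of copies of $D^i(\kappa)$. For a
subobject $M$ of a direct sum $D \oplus D'$ with image $M'$ in $D'$, we have
$\deg(M) \leq \deg(M \cap D) + \deg(M')$. The claim follows by induction on the number of
copies.

Thus (iii) fails exactly on the closed set $\bigcup_i Z_i$. Either this is all of $\Spec R$, or
we may remove it.
\end{proof}

The next lemma is what allows the Betti and Hodge numbers to jump.

\begin{lemma} \label{L:specialization}
Let $O$ be a $B$-algebra which is a discrete valuation ring, with fraction field $\kappa$ and
with residue field $k$ finite over $\Qp$. If $k$ is good, then so is $\kappa$.
\end{lemma}
\begin{proof}
Let $s$ be a uniformizer and put $\Lambda_n = O/s^n$. The representation
$\bV \otimes_B \Lambda_n$ is an iterated extension of copies of $\bV \otimes_B k$. Having
finite-dimensional cohomology is preserved by extensions of local systems, so every
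$\Lambda_n$ is good by Lemma~\ref{L:good finite}.

In what follows, $\approx$ denotes equality up to an error bounded independently of $n$. For a
perfect complex $F$ over $O$, we have exact sequences
\begin{equation} \label{eq:uct}
0 \to H^i(F)/s^n \to H^i(F \otimes^{\mathbf{L}}_O \Lambda_n) \to H^{i+1}(F)[s^n] \to 0
\end{equation}
whose last terms have bounded length. Also, for a submodule $H'$ of a finite $O$-module $H$,
\begin{equation} \label{eq:image}
\len\big(\operatorname{image}(H' \to H/s^nH)\big) \approx n \cdot \rank(H').
\end{equation}
By \eqref{eq:uct}, each side of (i) for $\Lambda_n$ is $\approx$ to $n$ times the same side for
$\kappa$. Dividing by $n$ and letting $n \to \infty$ proves (i) for $\kappa$.

By \eqref{eq:uct} and Proposition~\ref{P:descent}(b), the map $D^i(O)/s^n \to D^i(\Lambda_n)$ is
injective, with cokernel of bounded length. It respects the slope decompositions. By
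\eqref{eq:uct} for $F = \Fil^j \dR(O)$, the image of $\Fil^j D^i(O)_L$ has bounded colength in
$\Fil^j D^i(\Lambda_n)_L$. Together with \eqref{eq:image}, this gives
$\deg D^i(\Lambda_n) \approx n \deg D^i(\kappa)$, which proves (ii) for $\kappa$.

Finally, let $M_\kappa$ be a subobject of $D^i(\kappa) = D^i(O)[1/s]$. Let $M \subseteq D^i(O)$
be its inverse image, and let $M_n$ be the image of $M$ in $D^i(\Lambda_n)$, which is a
subobject. By \eqref{eq:image}, we have
$\len (M_n)_\lambda \approx n \dim_\kappa (M_\kappa)_\lambda$ for each $\lambda$. The module
$(M_n)_L \cap \Fil^j$ contains the image of $M_L \cap \Fil^j D^i(O)_L$, and the length of this
image is $\approx n \dim_\kappa ((M_\kappa)_L \cap \Fil^j)$. Hence there is a constant $c$ such
that
\[
0 \geq \deg(M_n) \geq n \deg(M_\kappa) - c
\]
for all $n$. This forces $\deg(M_\kappa) \leq 0$, which is (iii) for $\kappa$.
\end{proof}

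\begin{prop} \label{P:closed}
The bad maximal ideals form a Zariski closed subset of the maximal spectrum of $B$.
\end{prop}
\begin{proof}
Let $Y$ be an irreducible component of the closure in $\Spec B$ of the set of bad maximal
ideals. We must show that every closed point $x$ of $Y$ is bad. Bad points are dense in $Y$, so
by Lemma~\ref{L:constructible} there is a dense open subset $Y^\circ \subseteq Y$ consisting of
bad points. We may assume that $x \notin Y^\circ$. As $B$ is noetherian, we can choose a prime
$\mathfrak{q} \in Y^\circ$ specializing to $x$ such that the local ring of $B/\mathfrak{q}$ at
$x$ has dimension $1$.

The normalization of the affinoid algebra $B/\mathfrak{q}$ is finite over it. Let $O$ be its
local ring at a point above $x$. This is a discrete valuation ring whose fraction field is bad,
so its residue field $k$ is bad by Lemma~\ref{L:specialization}. The representation
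$\bV \otimes_B k$ is a finite direct sum of copies of the fiber of $\bV$ at $x$. By
Lemma~\ref{L:good finite}, $x$ is bad.
\end{proof}

\section{Generic finiteness and applications}
\label{S:applications}

We can now assemble the main theorem.

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Proposition~\ref{P:closed} and Lemma~\ref{L:good finite}, $Z$ meets every affinoid open of
$S$ in a Zariski closed subset. Hence $Z$ is Zariski closed. If $\rho_s$ has bounded image, it
stabilizes a lattice, so $\VV_s$ comes from a $\Zp$-local system. The reductions of the latter
modulo powers of $p$ have finite cohomology on $X_C$ by \cite[Theorem~5.1]{scholze}, and it
follows by passage to the limit that $s \notin Z$. A proper Zariski closed subset of an
irreducible rigid space is nowhere dense, so (a) follows.

Now let $s \notin Z$. By Theorem~\ref{T:criterion}, $H^i(X_C,\VV_s)$ is semistable over the
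field $L$ of Proposition~\ref{P:descent}. Its dimension over $\Qp$ is the dimension of
$H^i_{\dR}(X, \rho_s)$ over $K$, which is zero for $i > 2d$. By the theorem of \cite{albm, lnrz}
recalled as Theorem~\ref{T:duality}(a) below, $H^i(X_C,\VV_s)$ is the group of $C$-points of a
Banach--Colmez space, whose points over a larger algebraically closed field give the cohomology
over that field. A Banach--Colmez space with finite-dimensional group of $C$-points is
constant \cite{colmez}. This proves (b).
\end{proof}

\begin{cor} \label{C:rank one}
Suppose that $\Gamma$ is finitely generated. Then the topological local systems of rank one have
finite-dimensional cohomology on $X_C$, outside a nowhere dense closed analytic subset of
$\Hom(\Gamma, \Gm)^{\an}$.
\end{cor}
\begin{proof}
Each component of $\Hom(\Gamma, \Gm)^{\an}$ contains a character of finite order.
\end{proof}

\begin{cor} \label{C:curves}
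Let $X$ be a smooth proper connected curve over $K$, and choose a basis of the free group
$\Gamma = \pi_1(|X|)$, of cardinality $g$.
\begin{enumerate}
\item[(a)]
For $\rho \in \Hom(\Gamma, \GL_n(\Qp)) = \GL_n(\Qp)^g$ outside a closed subset of Haar measure
zero, the associated local system has finite-dimensional cohomology on $X_C$.
\item[(b)]
For $\rho$ outside a set of measure zero, the same holds on $Y_C$ for the local system attached
to $\tau \circ \rho$, for all finite \'etale covers $Y \to X$ and all algebraic representations
$\tau$ of $\GL_n$ over $\Qp$ simultaneously.
\end{enumerate}
\end{cor}
\begin{proof}
Fix $Y$ and $\tau$. Apply Theorem~\ref{T:main} to $Y$, with the pullback of the universal
covering of $|X|$, and to the family $\tau \circ \rho$ over $S = (\GL_n^g)^{\an}$. This space is
smooth and connected, and it contains the trivial representation. So near each $\Qp$-point, $Z$
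lies in the zero set of a nonzero convergent power series. Thus $Z \cap S(\Qp)$ is closed of
measure zero, which proves (a). There are only countably many pairs $(Y, \tau)$ up to
isomorphism, whence (b).
\end{proof}

\begin{remark}
For $g \geq 1$, the unbounded representations contain a nonempty open subset of $\GL_n(\Qp)^g$.
So by Corollary~\ref{C:curves}(b), a local system need not have a lattice even if all of its
tensor constructions have finite-dimensional cohomology on all finite \'etale covers.
\end{remark}

\begin{example} \label{exa:Tate}
Take $X = \Gm^{\an}/q^{\ZZ}$ with $q \in \Qp$ and $0 < |q| < 1$, and $\Gamma = \ZZ$. Let
$S = \Gm^{\an}$ parametrize the characters $1 \mapsto a$. The point $a = 1$ is not in $Z$. For
$a \neq 1$ the de Rham cohomology vanishes, since $\Gamma$ acts trivially on the de Rham
cohomology of $\Gm^{\an}$. The groups $H^k(X, \calV \otimes \Omega^j_X)$ all vanish unless the
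line bundle of degree $0$ defined by $a$ is trivial, that is, unless $a \in q^{\ZZ}$. By
Theorem~\ref{T:criterion},
\[
Z = \{q^k : k \in \ZZ,\ k \neq 0\}.
\]
For $q = p$, the points $a = p^{\pm 1}$ give the counterexample of \cite[\S 1.1]{lnrz}.
\end{example}

\section{Prescribing the cohomology}
\label{S:universal}

We finally prove Theorem~\ref{T:universal}. Its building block is one of the exceptional local
systems of Example~\ref{exa:Tate}.

\begin{hypothesis}
In \S\ref{S:universal}, we treat two cases at once. In the \emph{geometric case}, $C$ is any
complete algebraically closed extension of $\Qp$. In the \emph{arithmetic case}, $C$ is as
before, local systems are defined over $K$, and sheaves on $\Spa(C)$ carry an action of $G_K$.
The groups $\Hom$ and $\Ext$ are always computed over $C$, among $\Qp$-sheaves for the
v-topology. We write $\Ga$ for the untilted structure sheaf on $\Spa(C)$, and identify
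finite-dimensional $\Qp$-vector spaces with the corresponding constant sheaves.
\end{hypothesis}

\begin{defn} \label{D:BC}
A \emph{Banach--Colmez space} is a sheaf $W$ on $\Spa(C)$ for which there are exact sequences
\begin{equation} \label{eq:presentation}
0 \to M \to Y \to \Ga^e \to 0, \qquad 0 \to M_1 \to Y \to W \to 0
\end{equation}
with $M$ and $M_1$ finite-dimensional \cite{colmez, lebras}. In the arithmetic case, we require
these sequences to be $G_K$-equivariant, with $M$ and $M_1$ continuous representations and
$G_K$ acting on $\Ga^e$ in the standard way.

Every almost $\mathbb{C}_p$-representation is of the form $W(C)$ for such a $W$. Indeed, it is
by definition a Banach representation $A$ with $A/M \cong C^e/M_1$ for some finite-dimensional
subrepresentations $M$ and $M_1$. The fiber product of $A$ and $C^e$ over this common quotient
is an extension of $C^e$ by $M$, and its quotient by $M_1$ is $A$. By \cite[\S 3]{fontaine},
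every extension of $C^e$ by $M$ is the pullback of the fundamental exact sequence
\[
0 \to M \to (\mathbf{B}^+_{\mathrm{crys}})^{\varphi = p} \otimes M(-1) \to C \otimes M(-1) \to 0
\]
along a $C$-linear equivariant map. It thus consists of the $C$-points of a sequence as in
\eqref{eq:presentation}.
\end{defn}

\begin{theorem} \label{T:duality}
Let $f: X \to \Spa(C)$ be smooth and proper of pure dimension $d$, and let $\VV$ be a $\Qp$-local
system on $X$.
\begin{enumerate}
\item[(a)] The sheaves $R^if_*\VV$ are Banach--Colmez spaces, with groups of $C$-points
$H^i(X,\VV)$.
\item[(b)] There is a trace map $\mathrm{tr}: Rf_*\Qp(d)[2d] \to \Qp$ such that
$c \mapsto \mathrm{tr} \circ Rf_*(c)$ is a bijection
$\Hom(\VV, \Qp(d)[2d]) \to \Hom(Rf_*\VV, \Qp)$.
\item[(c)] We have $\Ext^i(\Ga, \Qp) = 0$ for $i \neq 1$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a) and (b), see \cite{albm} or \cite[\S 1.1]{lnrz}. For (c), see \cite[Theorem~3.8]{alb}.
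\end{proof}

\begin{defn}
Let $E = \Gm^{\an}/p^{\ZZ}$, with structure map $f: E_C \to \Spa(C)$. Let $\LL$ be the
topological local system of rank one with monodromy $p$. Let $\eta \in H^1(E, \Qp)$ be the class
of the $\ZZ$-covering $\Gm^{\an} \to E$; it is nonzero in $H^1(E_C, \Qp)$.
\end{defn}

\begin{lemma} \label{L:block}
We have $Rf_*\LL(1) \cong \Ga[-1] \oplus \Ga[-2]$, equivariantly on cohomology sheaves in the
arithmetic case. Moreover, cup product with $\eta$ is a bijection
$H^1(E_C, \LL^\vee) \to H^2(E_C, \LL^\vee)$.
\end{lemma}
\begin{proof}
The first assertion is the example in \cite[\S 1.1]{lnrz}; the second comes from the same
computation. By \cite[Theorem~1.8]{cdn}, the $\Qp$-cohomology of $\mathbb{G}_{m,C}^{\an}$ is
$\Qp$ in degree $0$ and vanishes in degrees $\geq 2$. In degree $1$, it is an extension $H$ of
$\Qp(-1)$ by $(\calO(\mathbb{G}_{m,C}^{\an})/C)(-1)$.

The complex $R\Gamma(E_C,\LL^\vee)$ is the fiber of the operator $u = 1 - p^{\epsilon}\gamma$ on
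$R\Gamma(\mathbb{G}_{m,C}^{\an}, \Qp)$. Here $\gamma$ is pullback by $T \mapsto pT$, and
$\epsilon = \pm 1$ depends on conventions. This operator is bijective on $\Qp$ and on
$\Qp(-1)$, and it multiplies $T^k$ by $1 - p^{k+\epsilon}$. So it kills the line spanned by
$T^{-\epsilon}$, and it is bijective on the Laurent series with no terms in degrees $0$ and
$-\epsilon$. It follows that $H^1(E_C, \LL^\vee) = \ker(u \mid H)$, that
$H^2(E_C,\LL^\vee) = \coker(u \mid H)$, and that the natural map from the kernel to the cokernel
is bijective. Up to sign, this map is cup product with $\eta$.
\end{proof}

We first realize $W$ up to a finite-dimensional kernel.

\begin{lemma} \label{L:first step}
For every Banach--Colmez space $W$, presented as in \eqref{eq:presentation}, there is an
extension of local systems
\[
0 \to M(1) \to \VV_1 \to \LL(1)^{\oplus e} \to 0
\]
on $E$ for which $R^1f_*\VV_1$ surjects onto $W$ with finite-dimensional kernel.
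\end{lemma}
\begin{proof}
Put $\LL' = \LL(1)^{\oplus e}$. Let $\mu: Rf_*M(1)[1] \to M$ be cup product with $\eta$ followed
by the trace. Consider the maps
\begin{equation} \label{eq:classes}
\Hom(\LL', M(1)[1]) \to \Hom(\LL', M(1)[2]) \to \Hom(Rf_*\LL', M) \to \Ext^1(\Ga^e, M).
\end{equation}
The first is cup product with $\eta$, and is bijective by Lemma~\ref{L:block}. The second is the
bijection of Theorem~\ref{T:duality}(b). The third is restriction to
$\tau_{\leq 1} Rf_*\LL' = \Ga^e[-1]$, and is bijective by Lemma~\ref{L:block} and the vanishing of
$\Ext^2(\Ga,\Qp)$. The composition takes $\beta$ to the restriction of $\mu \circ Rf_*(\beta)$.

Let $\VV_1$ be the extension defined by a class $\beta$. Since $f_*\LL' = 0$ and
$\Hom(\Ga,\Qp) = 0$, we have an exact sequence
\begin{equation} \label{eq:V1}
0 \to H^1(E_C, \Qp) \otimes M(1) \to R^1f_*\VV_1 \to \Ga^e \to 0.
\end{equation}
The map $\mu$ and the identity of $Rf_*\LL'$ extend to a morphism of triangles
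\[
\big(Rf_*M(1) \to Rf_*\VV_1 \to Rf_*\LL'\big) \longrightarrow
\big(M[-1] \to \fib(\mu \circ Rf_*(\beta)) \to Rf_*\LL'\big).
\]
Take cohomology sheaves in degree $1$. We find that the pushout of \eqref{eq:V1} along
$\mu: H^1(E_C,\Qp) \otimes M(1) \to M$ has class equal, up to a fixed sign, to the image of
$\beta$ under \eqref{eq:classes}. So there is a unique $\beta$ for which this pushout is
isomorphic to the extension $Y$. The map $\mu$ is surjective, by Poincar\'e duality and because
$\eta \neq 0$. Hence $R^1f_*\VV_1 \to Y \to W$ is surjective with finite-dimensional kernel.

In the arithmetic case, $\beta$ is fixed by $G_K$ by uniqueness. Since $H^0(E_C,\LL^\vee) = 0$,
the Hochschild--Serre spectral sequence shows that $\beta$ comes from a class over $K$. The
isomorphism of the pushout with $Y$ is unique because $\Hom(\Ga^e, M) = 0$, so it is
equivariant.
\end{proof}

To remove the kernel without creating new cohomology, we pass to a variety with vanishing first
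Betti number.

\begin{defn}
Let $T \subset \mathbb{P}^5_{\Qp}$ be the surface defined by $\sum_{a=1}^6 a^k x_a^2 = 0$ for
$k = 0,1,2$. All $3 \times 3$ minors of the coefficient matrix are nonzero, so every point of $T$
has at least four nonzero coordinates. It follows that $T$ is a smooth complete intersection,
and that the involution changing the signs of $x_4, x_5, x_6$ has no fixed points on $T$. By the
Lefschetz hyperplane theorem, $T_C$ is connected and $H^1(T_C, \Qp) = 0$.

Let $\pi: E \times T \to X_0$ be the quotient by the product of this involution with inversion
on $E$. Then $X_0$ is a smooth projective threefold over $\Qp$, and $\pi$ is \'etale of degree
$2$. Write $\pi_*\Qp = \Qp \oplus \chi$. Let $\mathrm{pr}: E \times T \to E$ be the projection,
and let $h: X_{0,C} \to \Spa(C)$ be the structure map.
\end{defn}

By Definition~\ref{D:BC}, the two cases of the following statement give the two parts of
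Theorem~\ref{T:universal}.

\begin{theorem}
For every Banach--Colmez space $W$, there is a $\Qp$-local system $\VV$ on $X_0$ with
$h_*\VV = 0$ and $R^1h_*\VV \cong W$.
\end{theorem}
\begin{proof}
For a local system $\mathbb{W}$ on $E$, put $\mathbb{W}' = \pi_*\mathrm{pr}^*\mathbb{W}$. We have
$R^j\mathrm{pr}_*\mathrm{pr}^*\mathbb{W} = \mathbb{W} \otimes H^j(T_C,\Qp)$, and therefore
$R^ih_*\mathbb{W}' = R^if_*\mathbb{W}$ for $i = 0,1$. Since inversion acts by $-1$ on
$H^1(E_C,\Qp)$, we get in particular
\[
R^1h_*\Qp = 0, \qquad h_*\chi = 0, \qquad R^1h_*\chi = H^1(E_C,\Qp).
\]
Take $\VV_1$ as in Lemma~\ref{L:first step}. Then $\VV_1'$ contains
$M(1) \oplus (M(1) \otimes \chi)$. Let $\VV_2$ be its quotient by the first summand, so that
\[
0 \to M(1) \otimes \chi \to \VV_2 \to (\LL(1)^{\oplus e})' \to 0
\]
is exact. The outer terms are killed by $h_*$, so $h_*\VV_2 = 0$. The connecting map from
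$\Ga^e$ to the finite-dimensional space $R^2h_*(M(1) \otimes \chi)$ vanishes by
Theorem~\ref{T:duality}(c). Thus $R^1h_*\VV_2$ is an extension of $\Ga^e$ by
$H^1(E_C,\Qp) \otimes M(1)$. Comparing with \eqref{eq:V1}, we see that the map
$R^1f_*\VV_1 = R^1h_*\VV_1' \to R^1h_*\VV_2$ is an isomorphism.

We therefore have $W \cong (R^1h_*\VV_2)/M_2$ for a finite-dimensional subspace
$M_2 \subset H^1(X_{0,C}, \VV_2)$. The inclusion of $M_2$ is a class in
$H^1(X_{0,C}, M_2^\vee \otimes \VV_2)$. In the arithmetic case, this class is fixed by $G_K$, and
it descends to $K$ because $h_*\VV_2 = 0$. It defines an extension of local systems
\[
0 \to \VV_2 \to \VV \to M_2 \to 0.
\]
In the exact sequence
\[
0 \to h_*\VV \to M_2 \to R^1h_*\VV_2 \to R^1h_*\VV \to M_2 \otimes R^1h_*\Qp = 0,
\]
the connecting map is the given inclusion, up to sign. Hence $h_*\VV = 0$ and
$R^1h_*\VV \cong W$.
\end{proof}

\begin{remark}
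In the geometric case, one can perform the last extension directly on $E$, with $\VV_1$ in place
of $\VV_2$. The first cohomology of the result is an extension of a subspace of
$H^1(E_C,\Qp) \otimes M_2$ by $W$, and lifting a basis splits this extension. So every
Banach--Colmez space already occurs on the Tate curve, up to a finite-dimensional direct summand.
\end{remark}

\end{document}
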